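\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Al}{\mathbb{A}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Addition with a purely multiplicative relation]{Definability of multiplication in Presburger arithmetic expanded with a purely multiplicative relation}
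\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $R$ be a relation on the positive integers which is invariant under all permutations of the primes. We prove that either $R$ is a Boolean combination of the equations $x_i=x_j$ and $x_i=1$, or multiplication is first-order definable in $\langle\NN,+,R\rangle$. Hence no non-trivial part of Skolem arithmetic can be added to Presburger arithmetic without losing decidability. The result is unconditional. It applies, among others, to the primes, the squares of primes, the powerful numbers, the perfect powers and the Liouville function.
\end{abstract}

\subjclass[2020]{Primary 03B25; Secondary 11U05, 11N36, 37A44}
\keywords{Presburger arithmetic, Skolem arithmetic, Definability, Decidability, Primes, Liouville function}

\maketitle

\section{Introduction}

This paper concerns the structures $\langle\NN,+,R\rangle$ in which the relation $R$ knows only how its arguments factor. Every permutation of the primes extends to an automorphism of the multiplicative monoid of positive integers, and we call $R$ \emph{purely multiplicative} if it is invariant under all of these. Examples are divisibility, coprimality, primality, being a square, and having an even number of prime factors. Every relation definable without parameters in Skolem arithmetic is another example.

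Two lines of research lead to these structures. The first asks which traces of multiplication can be added to addition without losing decidability. This is how Khani, Valizadeh and Zarei \cite{KVZ} frame their theorem that $\langle\ZZ,+,0,1,\lfloor\alpha x\rfloor\rangle$ is decidable for computable transcendental $\alpha$. In the presence of the order, one may add $\lfloor\alpha x\rfloor$ for quadratic $\alpha$ \cite{Hier}, the largest power of a fixed prime dividing $x$ \cite{Buchi}, or multiplication restricted to the powers of $2$ \cite{Sem}. Each of these traces refers to the size of a number or to a particular prime. It is natural to ask whether some decidable trace does neither.

The second line, surveyed in \cite{Bes}, asks which relations define multiplication together with addition. Divisibility \cite{Rob}, the squares \cite{Put}, coprimality \cite{Woods} and the squarefree numbers \cite{BT} do so. Bateman, Jockusch and Woods \cite{BJW} obtained the same conclusion for the primes under Dickson's conjecture. Closest to our work is the recent theorem of Nieuwveld \cite{Nie}, based on the framework of \cite{KNO}, that Presburger arithmetic with the primes is undecidable unconditionally. That paper leaves the definability of multiplication open.

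These results treat one relation at a time. Here we settle the question for all purely multiplicative relations, of all arities. Call a relation \emph{trivial} if it is a Boolean combination of the equations $x_i=x_j$ and $x_i=1$. We prove that \emph{every non-trivial purely multiplicative relation defines multiplication together with addition}. The proof also covers relations which single out finitely many primes.

The next two propositions are known, and they show the method in its simplest form. Say that a collection of finite relations is \emph{coded} in a structure if there is one formula $\psi(\bar x;\bar y)$ such that each member of the collection is defined by some instance $\psi(\bar x;\bar b)$. Nothing is required of the other instances.

\begin{prop}[cf.\ \cite{Put,BJW}]\label{prop-squares}
If the sets $\{0,1,4,\ldots,M^2\}$ are coded in an expansion of $\langle\NN,+\rangle$, and in particular if all finite sets are, then multiplication is definable.
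\end{prop}
\begin{proof}
We have $y=x^2$ if and only if $y$ and $y+2x+1$ are consecutive elements of an instance which begins with $0,1$ and in which each gap exceeds the previous one by $2$. Now use $2xy=(x+y)^2-x^2-y^2$.
\end{proof}

\begin{prop}[\cite{Woods}]
Addition and coprimality define multiplication.
\end{prop}
\begin{proof}
Given $F\subseteq[0,M]$, choose distinct primes $p_t>M$ and a number $n$ with $p_t\mid n+t$ for $t\in F$. Put $a=\prod p_t$. Then $F=\{t\le M:\gcd(a,n+t)>1\}$, so all finite sets are coded.
\end{proof}

For a general $R$ we cannot prescribe patterns in this way, since that would require statements such as the conjectures of Dickson and Chowla. Instead we combine a bounded number of patterns, each only partly under our control. The proof goes as follows.

\begin{itemize}
\item[Step 1.] We show that several weak ways of describing finite sets suffice, and we introduce three kinds of purely multiplicative sets (Section \ref{secCodes}).
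\item[Step 2.] For \emph{sparse} sets, such as the powerful numbers, we recover squaring by polynomial extrapolation from powers of primes (Section \ref{secSparse}).
\item[Step 3.] For \emph{avoidable} sets containing the primes, a sieve codes every tuple up to a bounded error, and the gaps of the set remove the error (Section \ref{secSieve}).
\item[Step 4.] For \emph{oscillating} sets, such as a level set of the Liouville function, we use joinings to find pairs of patterns which differ at isolated places (Section \ref{secErg}).
\item[Step 5.] We reduce all sets to these three cases, and all relations to sets (Section \ref{secRel}).
\end{itemize}
The last section discusses the limits of the result.

\begin{convention}\hfil
\begin{itemize}
\item[(1)] $\cN$ is an expansion of $\langle\NN,+\rangle$, and ``definable'' and ``coded'' refer to $\cN$. The order, all constants, and multiplication by and congruence modulo a fixed number are definable.
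\item[(2)] We freely use that a fixed formula, applied to boundedly many coded relations and numerical parameters, gives coded relations. A binary word is identified with its length and its set of $1$'s.
\item[(3)] $\NN_W$ is the set of positive integers coprime to $W$, and $p$ denotes a prime. We write $v_p$ for the $p$-adic valuation, $\Omega=\sum_pv_p$, and $\rad(n)=\prod_{p\mid n}p$. A number is \emph{$d$-full} if each of its non-zero exponents is at least $d$, and \emph{powerful} if it is $2$-full. The \emph{powerful part} of $n$ is $\prod_{v_p(n)\ge2}p^{v_p(n)}$.
\item[(4)] We use the classical bound $O(X^{1/d})$ for the number of $d$-full integers up to $X$. It implies that $O(XQ^{-1/2})$ integers up to $X$ have powerful part greater than $Q$.
\end{itemize}
\end{convention}

\subsection*{A note on borrowed ideas}
Subtracting two blocks of primes, as we do in Section \ref{secSieve}, is an idea found in \cite{Nie}. Combining bounded gaps with almost primes goes back to Pintz \cite{Pintz}. The coding by first occurrences in Lemma \ref{lma-rec} is modelled on arguments of Hieronymi, Tychonievich and Walsberg \cite{HT,HW}, and Lemma \ref{lma-Omega} is a variant of a theorem of Charamaras and Richter \cite{CR}. The recent results that we need are stated as Facts. One of them, Fact \ref{fact-TT}, is quoted from a preprint.

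\section{Describing finite sets in $\cN$}\label{secCodes}

\begin{lem}\label{lma-codes}
Each of the following implies that multiplication is definable.
\begin{itemize}
\item[(1)] There are $K\in\NN$ and a coded collection which contains, for every finite non-empty $F\subseteq\NN$, a set $\{k_t(P+t):t\in F\}$ with $P>K\max F$ and $k_t\in\{1,\ldots,K\}$.
\item[(2)] There are $\delta>0$ and a coded collection which contains, for every $M$, all subsets of some $E\subseteq[0,M)$ with $|E|\ge\delta M$.
\end{itemize}
\end{lem}
\begin{proof}
In (1), we have $t\in F$ if and only if $Kt<P$ and $k(P+t)$ lies in the given set for some $1\le k\le K$. So all finite sets are coded.

For (2), we verify (1) with $K=\lceil4/\delta\rceil$. Given $F$ and $P>K\max F$, let $M$ be a large multiple of $K\prod_{t\in F}(P+t)$, and cut $[0,M)$ into blocks of the latter length. We can assign to each $t\in F$ its own block in which $E$ has density at least $\delta/2$. This block is a disjoint union of $K$-term progressions of difference $P+t$, and one of them contains two points $a_t<a_t'$ of $E$. The sets $\{a_t\}$ and $\{a'_t\}$ are coded. Hence so is the set of distances from a point of the first to the next point of the second.
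\end{proof}

\begin{lem}\label{lma-val}
Let $\sigma:\NN\to\{0,1\}$ be non-constant. Suppose that a coded collection contains, for every $p\nmid W$ and for some arbitrarily long intervals $I$, the set
\[E=\{y\in I\cap\NN_W:\sigma(v_p(y))=1\}.\]
Then multiplication is definable.
\end{lem}
\begin{proof}
Taking complements, assume $\sigma(0)=0$, and let $j$ be least with $\sigma(j)=1$. Let $E'=\{y\in E:y\equiv1\bmod W\}$. It lies in the progression $\{y\equiv1\bmod W:p^j\mid y\}$, and of two consecutive terms of this progression at least one has valuation exactly $j$. So $E'\cup(E'+Wp^j)$ contains all its terms in $I$, except possibly the first. After translating, truncating and dividing by $W$, we see that the sets $\{0,p^j,\ldots,Mp^j\}$ are coded by some formula.

Let $D(q,y)$ say that an instance of this formula is a progression of difference $q$ which starts at $0$ and contains $y$. Then $D(q,y)$ implies $q\mid y$, and the converse holds for $q=p^j$. Given $F\subseteq[1,M]$, choose distinct primes $p_t>MW$ for $t\in F$, and $P\ge\max p_t^j$. Choose $n$ such that $p_t^j\mid n+t$ for $t\in F$, and such that $n$ is divisible by all powers up to $P$ of the other primes. Then
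\[F=\{t\in[1,M]:D(q,n+t)\text{ for some }M<q\le P\}.\]
Indeed, if $t\notin F$ then none of the chosen primes divides $n+t$. So a divisor $q\le P$ of $n+t$ divides $n$, hence $t$, and $q\le M$. Thus all finite sets are coded.
\end{proof}

To be able to remove a fixed factor from an argument, we widen the class of relations.

\begin{dfn}
A relation $R\subseteq\NN_W^r$ is \emph{symmetric} if it is invariant under all permutations of the primes not dividing $W$. For $\bar c\in\NN_W^r$ and $W'=Wc_1\cdots c_r$, put
\[R_{\bar c}=\{\bar x\in\NN_{W'}^r:(c_1x_1,\ldots,c_rx_r)\in R\}.\]
If $R$ is definable and symmetric, so is $R_{\bar c}\subseteq\NN_{W'}^r$.
\end{dfn}

\begin{dfn}\label{dfn-kinds}
Let $B\subseteq\NN_W$ be symmetric. For $c\in\NN_W$ and $j\geq0$, put $\tau_c(j)=1_B(cp_1\cdots p_j)$, where the $p_i$ are distinct primes not dividing $Wc$. We call $B$
\begin{itemize}
\item[(1)] \emph{sparse} if, for some $d\ge2$, it consists of $d$-full numbers and contains $p^d$ for all $p\nmid W$;
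\item[(2)] \emph{avoidable} if for all $c\in\NN_W$ and $K\in\NN$ there is $c'\in\NN_{Wc}$ with $\tau_{cc'}(0)=\cdots=\tau_{cc'}(K)=0$;
\item[(3)] \emph{oscillating} if, for some $K$, no $K+1$ consecutive values of $\tau_1$ are equal.
\end{itemize}
\end{dfn}

\section{Sparse sets}\label{secSparse}

Consecutive $d$-th powers are the values of a polynomial of degree $d$, and this is a linear condition on them. The difficulty is that other elements of a sparse set may satisfy the same condition. We first show that this does not happen in most short intervals.

\begin{notation}
Fix $d\ge2$, and put $L=d^2+1$ and $\gamma=1/(5d^{d+2})$. Let $\cS_Q=\{ba^d:a\ge1,\ 1\le b\le Q\}$. An element of $\cS_Q$ has a unique such representation with $b$ free of $d$-th powers, and this $b$ is its \emph{class}. A finite sequence $(x_j)$ is \emph{polynomial} if $\Delta^{d+1}x=0$, where $\Delta$ is the difference operator.
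\end{notation}

\begin{lem}\label{lma-clean}
Fix $0<\varepsilon<\gamma/2$. Let $Q=N^{\gamma/(2L)}$, $H=\lfloor N^\varepsilon\rfloor$ and $0\le u\le2N^{2/3}$. For all but $o(N)$ integers $n\in[N,2N]$, uniformly in $u$, every polynomial sequence $x_1,\ldots,x_L\in\cS_Q$ with
\begin{equation}\label{eq-window}
|x_j^{1/d}-n-ju|\le(L+1)H\qquad(1\le j\le L)
\end{equation}
has the form $x_j=b(a+jv)^d$, where $b$ is the class of every term and the $a+jv$ are positive integers.
\end{lem}
\begin{proof}
Write $x_j=b_ja_j^d$ with $b_j$ the class, and put $y_j=x_j^{1/d}$. The sequence $e_j=x_j-(n+ju)^d$ is polynomial and is $O(HN^{d-1})$. By Taylor's formula,
\[y_j=n+ju+\frac{e_j}{dn^{d-1}}+O(HN^{-1/3}),\qquad\text{so}\qquad\Delta^{d+1}y=O(N^{-1/4}).\]

Suppose all $b_j$ equal $b$. For large $N$ the integers $\Delta^{d+1}a$ then vanish, so $a_j=A(j)$ with $\deg A\le d$. The polynomial $bA^d$ agrees at $L>d^2$ points with one of degree at most $d$. Hence $\deg A\le1$, as required.

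Now fix a non-constant vector $(b_j)$, and let $\chi$ be the indicator of $\{j:b_j=b_1\}$. A non-constant polynomial of degree at most $d$ takes values in $\{0,1\}$ at no more than $2d<L$ points. So $\Delta^{d+1}\chi(i)\ne0$ for some $i$. Suppose that $n$ and $n'$ admit sequences $x$ and $x'$ with these classes, and that $|n-n'|\le N^\gamma$. Then
\[y'_j-y_j=(a'_j-a_j)b_j^{1/d}=n'-n+O(H).\]
Thus $\xi=\Delta^{d+1}(y'-y)(i)$ is an algebraic integer of degree at most $d^{d+2}$ whose conjugates are $O(N^\gamma)$. Since $\xi=O(N^{-1/4})$, its norm is $O(N^{1/5-1/4})$, and so $\xi=0$. The $d$-th roots of distinct classes are linearly independent over $\QQ$ \cite{Besi}. Therefore the terms of class $b_1$ in $\xi$ sum to zero, which gives $(n'-n)\Delta^{d+1}\chi(i)=O(H)$.

Each non-constant vector of classes thus occurs for $O(H)$ values of $n$ in any interval of length $N^\gamma$. In total there are $O(Q^LHN^{1-\gamma})=o(N)$ exceptions.
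\end{proof}

Part (1) below is a special case of \cite[Theorem 1.7]{MSTT}, summed over boxes of side $N^{2/3}$. Part (2) is the usual upper bound sieve \cite[Chapter 2]{HR}. Here $\varphi$ is Euler's function.

\begin{fact}\label{fact-AP}
Call $(n,v)\in\NN_1^2$ \emph{good} if $n+v,\ldots,n+Lv$ are all prime.
\begin{itemize}
\item[(1)] For large $N$, there are $\gg N^{5/3}/\log^LN$ good pairs with $N<n\le2N$ and $N^{2/3}<v\le2N^{2/3}$.
\item[(2)] Given $n$ and an interval of length $H\in[2,n]$, the pair $(n,v)$ is good for $O\big((n/\varphi(n))^LH/\log^LH\big)$ values of $v$ in the interval.
\end{itemize}
\end{fact}

\begin{prop}\label{prop-sparse}
Let $c>0$, and let $B_N$, for large $N$, be coded sets such that
\begin{itemize}
\item[(i)] $p^d\in B_N$ for every prime $p\in[N,3N]$;
\item[(ii)] $|B_N\setminus\cS_Q|=O(NQ^{-c})$, uniformly for $Q\ge1$.
\end{itemize}
Then multiplication is definable.
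\end{prop}
\begin{proof}
Take $Q$ and $H$ as in Lemma \ref{lma-clean}, with $\varepsilon$ so small that $HQ^{-c}\to0$. By Fact \ref{fact-AP}(1) there is $u\in[0,2N^{2/3}]$ such that $\gg NH/\log^LN$ good pairs lie in $[N,2N]\times[u,u+H]$. Let $X$ be the set of their first coordinates. Part (2) gives $\sum_{n\in X}(n/\varphi(n))^L\gg N$. Since $\sum_{n\le2N}(n/\varphi(n))^{2L}\ll N$, the Cauchy--Schwarz inequality yields $|X|\gg N$.

Hence there is $\delta>0$, independent of $N$, such that $X_0=X\cap[n,n+H]$ has at least $\delta H$ elements for $\gg N$ values of $n\in[N,2N]$. By (ii), only $o(N)$ values of $n$ allow an element of $B_N\setminus\cS_Q$ to satisfy one of the inequalities \eqref{eq-window}. Fix $n$ which is not among these, which satisfies Lemma \ref{lma-clean} both for $u$ and for $0$, and for which $|X_0|\ge\delta H$.

Let $Y$ be the set of $x_0\in[n^d,(n+H)^d]$ which begin a polynomial sequence $x_0,x_1,\ldots,x_L$ whose other terms lie in $B_N$ and satisfy \eqref{eq-window}. The sets $Y$ are coded, with the endpoints of the intervals as parameters. By the choice of $n$ we have $Y\subseteq\cS_Q$, and by (i) we have $a^d\in Y$ for all $a\in X_0$.

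Apply Szemer\'edi's theorem \cite{Sze} to $X_0$ on blocks of bounded length. It gives $q=O(1)$ such that
\[X_1=\{a:a+q,\ldots,a+Lq\in X_0\}\]
has $\gg H$ elements. Consider any increasing polynomial sequence $x_1,\ldots,x_L\in Y$ with $\Delta^dx=d!\,q^d$. By the choice of $n$ it has the form $b(a+jv)^d$. Then $bv^d=q^d$, so $b=1$ and $v=q$. The polynomials $(t+jq)^d$, for $1\le j\le d+1$, span all polynomials in $t$ of degree at most $d$. So $a$ and $a^2$ are rational linear combinations of the $x_j$, with coefficients depending only on $d$ and $q$. As $q$ is bounded, we have coded the graph of squaring on a set containing $X_1$.

Finally, fix $M$ and let $N$ be large. For $1\le t\le M$, apply Szemer\'edi's theorem to $X_1$ on progressions of difference $t$ and bounded length. We find $a,a+kt,a+2kt\in X_1$, where $k\geq1$ is bounded independently of $t$, $M$ and $N$. Any such triple in the domain of our graph determines $t^2$ through
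\[2k^2t^2=a^2-2(a+kt)^2+(a+2kt)^2.\]
So the sets $\{0,1,\ldots,M^2\}$ are coded, and Proposition \ref{prop-squares} applies.
\end{proof}

\begin{cor}\label{crl-sparse}
If a sparse set is definable, then so is multiplication.
\end{cor}
\begin{proof}
Let $B$ be the set, and put $B_N=B\cap[1,(3N)^d]$. A $d$-full number has the form $ba^d$ with $b$ being $(d+1)$-full. Summing over such $b$ gives
\[|B_N\setminus\cS_Q|\le\sum_{b>Q}3Nb^{-1/d}\ll NQ^{-1/(d(d+1))}.\qedhere\]
\end{proof}

\section{Avoidable sets}\label{secSieve}

We need many primes in a tuple, while all nearby integers have boundedly many large prime factors. The estimates below are Theorems 3.5(i) and 3.6(i) and Proposition 4.2 of \cite{Poly}. The last assertion is the lower bound of Maynard \cite{May} and Tao, in the smooth form used in \cite[Section 5]{Poly}.

\begin{fact}\label{fact-sieve}
Fix distinct integers $s_1,\ldots,s_h$. Let $F:[0,\infty)^h\to\RR$ be a finite sum of products of smooth functions of one variable, each product being supported in $\sum t_j\le1/9$. Let $x\to\infty$, $w=\log\log\log x$ and $W_x=\prod_{p\le w}p$. With $\mu$ the M\"obius function, put
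\[\nu(n)=\Bigg(\sum_{\substack{e_j\mid n+s_j,\ \gcd(e_j,W_x)=1\\(1\le j\le h)}}\mu(e_1)\cdots\mu(e_h)\,F\Big(\frac{\log e_1}{\log x},\ldots,\frac{\log e_h}{\log x}\Big)\Bigg)^2.\]
Let $\EE$ be the average over $n\in[x,2x]$ in a class modulo $W_x$ in which all $n+s_j$ are coprime to $W_x$. Put $\beta=(\varphi(W_x)W_x^{-1}\log x)^{-h}$, $G=\partial_1\cdots\partial_hF$, $I=\int G^2$ and $J_i=\int(\int G\,dt_i)^2$. Then
\begin{gather*}
\EE\,\nu(n)=(I+o(1))\beta,\qquad\EE\,\nu(n)1_{n+s_i\text{ prime}}=(J_i+o(1))\beta,\\
\EE\,\nu(n)1_{p\mid n+s_j}\ll\frac{\log p}{p\log x}\,\beta\qquad(p\le x^{1/(10h)}).
\end{gather*}
Moreover, $\sum_iJ_i/I$ can be made arbitrarily large by the choice of $h$ and $F$, even with $1/10$ in place of $1/9$.
\end{fact}

In the next lemma it is essential that $K$ does not depend on $V$.

\begin{lem}\label{lma-sieve}
For every $m$ there is $k$, and then for every $h$ there is $K$, with the following property. Let $\cH\subseteq[1,h]$ have $k$ elements, let $h!\mid V$, and let $\gcd(b+i,V)=1$ for all $i\in\cH$. Then there is a positive $n\equiv b\bmod V$ such that
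\begin{itemize}
\item[(1)] $n+i$ is prime for at least $m$ elements $i\in\cH$;
\item[(2)] for $1\le j\le h$, the largest divisor of $n+j$ coprime to $V$ is squarefree and has at most $K$ prime factors.
\end{itemize}
\end{lem}
\begin{proof}
Choose $k$ and a function $F_*$ of $k$ variables as in Fact \ref{fact-sieve}, with support bound $1/10$ and $\sum J_i/I>m$. Let $F_0\ne0$ be smooth and supported in $[0,1/(100h)]$, and put
\[F(t)=F_*\big((t_i)_{i\in\cH}\big)\prod_{j\notin\cH}F_0(t_j).\]
Then $\sum_{i\in\cH}J_i/I>m$ also for $F$. Form $\nu$ with $s_j=j$. Let $n$ range over the integers in $[x,2x]$ which are congruent to $b$ modulo $V$ and divisible by every prime $p\le w$ with $p\nmid V$. Such a prime exceeds $h$, so it divides no $n+j$.

The numbers $n+j$ with $j\notin\cH$ need not be coprime to $W_x$. Nevertheless the three estimates hold for this average, the second one for $i\in\cH$. To see this, expand the square as a sum over $(e_j)$ and $(e'_j)$, and put $q_j=\operatorname{lcm}(e_j,e'_j)$. For large $x$, the prime factors of the $q_j$ exceed $h$ and do not divide our modulus. So a term contributes only if the $q_j$ are pairwise coprime. Its density is then $\prod q_j^{-1}$ in the first average. The same holds in the third, for $p>w$, after replacing $q_j$ by $\operatorname{lcm}(q_j,p)$. In the second average only $q_i=1$ contributes, and the density is $(W_x/\varphi(W_x))\prod\varphi(q_j)^{-1}$ times that of the primes in $[x,2x]$. Since $\prod q_j\le x^{2/9}$, the total errors are negligible, by the Bombieri--Vinogradov theorem in the second case. These main terms involve neither the shifts nor $b$ nor $V$. They therefore equal the main terms for any fixed admissible $h$-tuple, to which Fact \ref{fact-sieve} applies.

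Choose $n$ with probability proportional to $\nu(n)$. For large $x$, the expected number of primes $n+i$ with $i\in\cH$ is at least $m$, so (1) has probability at least $1/k$. The probability that some $n+j$ has a prime factor in $(w,x^\varepsilon]$ is $O(\varepsilon)$. We make it less than $1/(2k)$, with $\varepsilon$ depending only on $m$ and $h$. Since $\nu(n)\le x^{o(1)}$, the probability that some $n+j$ is divisible by the square of a prime larger than $x^\varepsilon$ is $o(1)$. So we can take $K=\lceil2/\varepsilon\rceil$.
\end{proof}

For the rest of this section, let $B\subseteq\NN_W$ be an avoidable set containing all primes $p\nmid W$. A \emph{pattern} is a set of the form $\{j\in[1,h]:n+j\in B\}$.

\begin{lem}\label{lma-pattern}
For every $m$ there is $k$ such that every set $\cH$ of $k$ positive multiples of $Wk!$ contains a pattern with exactly $m$ elements.
\end{lem}
\begin{proof}
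Take $k$ and $K$ from Lemma \ref{lma-sieve}, with $h=\max\cH$. The set $\cH$ misses a residue class modulo every prime, so there is $b_0>0$ with $\gcd(b_0+i,Wh!)=1$ for all $i\in\cH$. For $j\le h$, let $c_j$ be the largest divisor of $b_0+j$ composed of primes dividing $Wh!$. Let $V_0$ be a power of $Wh!$ so high that $n+j$ has the same largest such divisor whenever $n\equiv b_0\bmod V_0$.

For each $j\notin\cH$ with $c_j\in\NN_W$, avoidability provides $c'_j$ for the pair $(c_j,K)$. By symmetry we may take the $c'_j$ coprime to each other and to $V_0$. Impose also the congruences $n+j\equiv c'_j\bmod(c'_j)^2$. A prime factor of $c'_j$ exceeds $h$, so it divides no other number in $n+[1,h]$. Apply Lemma \ref{lma-sieve} with $V=V_0\prod(c'_j)^2$. For $j\notin\cH$, either $n+j\notin\NN_W$, or $n+j=c_jc'_jz$ where $z$ is a product of at most $K$ distinct primes not dividing $V$. In both cases $n+j\notin B$. So the pattern at $n$ lies in $\cH$ and has at least $m$ elements. Truncate it.
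\end{proof}

\begin{prop}\label{prop-avoid}
If $B$ is definable, then so is multiplication.
\end{prop}
\begin{proof}
Apply Lemma \ref{lma-pattern} with $m=2$ to $\cH=\{iWk!\,t:1\le i\le k\}$. We obtain a constant $K$ such that, for every $t\ge1$, two consecutive elements of $B$ differ by one of $t,2t,\ldots,Kt$.

Now fix any $m$, and the corresponding $k$. Let $M$ be a multiple of $Wk!$, and choose one multiple of $Wk!$ from each of the blocks $[iM,(i+1)M)$, for $1\le i\le k$. Every such choice contains a pattern with $m$ elements. By the pigeonhole principle, there are $m$ blocks whose product contains a set $D_M$ of at least $\eta M^m$ patterns, viewed as increasing tuples, where $\eta=2^{-k}(Wk!)^{-m}$. Put
\[Z=\bigcup_M(D_M-D_M)\subseteq\ZZ^m.\]
Given more than $1/\eta$ vectors, the corresponding translates of $D_M$ cannot be disjoint for large $M$, so two of the vectors differ by an element of $Z$. A maximal set $V$ with no two elements differing in this way is thus finite, and $V+Z=\ZZ^m$. So there is $R_m$ such that every vector of $\ZZ^m$ is within $R_m$ of $Z$ in the maximum norm.

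Suppose $v=a'-a$ has positive entries, where $a,a'\in D_M$. Then $\{v_1,\ldots,v_m\}$ is the set of distances from an element of the pattern $a$ to the next element of the pattern $a'$. These sets are therefore coded, by a formula independent of $m$.

Let $F=\{t_1,\ldots,t_m\}$, and take $P>\max(K\max F,\,2R_m+2)$. Choose consecutive elements $y_i<y'_i$ of $B$ with $y'_i-y_i=k_i(P+t_i)$ and $1\le k_i\le K$. There is $v\in Z$ with $y_i<v_i<y'_i$ for all $i$. The lengths of the gaps of $B$ which meet $\{v_1,\ldots,v_m\}$ form the set $\{k_i(P+t_i):i\le m\}$. Lemma \ref{lma-codes}(1) applies.
\end{proof}

\section{Oscillating sets}\label{secErg}

Membership in an oscillating set may depend on the parity of $\Omega(n)$, which the sieve does not control. We use ergodic theory instead. A \emph{system} $(X,\mu,T)$ is an invertible measure preserving transformation of a standard probability space, not necessarily ergodic. Its Kronecker $\sigma$-algebra $\cK$ is the one for which $L^2(\cK)$ is the closed span of the eigenfunctions. Recall that $\psi\perp L^2(\cK)$ if and only if the spectral measure of $\psi$ has no atoms. In that case $\langle\psi\circ T^n,F\rangle\to0$ outside a set of $n$ of density zero, for each $F\in L^2$.

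\subsection{Coding by recurrence}
Fix a coded collection $\mathcal W$ of binary words. Call a measurable set $D$ in a system \emph{readable} if, for almost every $x$, all finite factors of $(1_D(T^hx))_{h\in\ZZ}$ belong to $\mathcal W$.

\begin{lem}\label{lma-rec}
Suppose that the following hold.
\begin{itemize}
\item[(a)] For some readable $D$, the sequence $(1_D(T^hx))_h$ is aperiodic with positive probability.
\item[(b)] There is $\delta>0$ such that for every $M$ there are a system, a readable $D$, a set $E\subseteq[0,M)$ with $|E|\ge\delta M$, and a set $C\in\cK$ of positive measure on which
\[\mu\Big(T^{-e}D\setminus\bigcup_{e'\in E\setminus\{e\}}T^{-e'}D\ \Big|\ \cK\Big)>0\qquad\text{for all }e\in E.\]
\end{itemize}
Then multiplication is definable.
\end{lem}
\begin{proof}
Fix $M$ and the data of (b). After shrinking $C$ within $\cK$, there are sets $u_e\subseteq[0,M)$ with $u_e\cap E=\{e\}$ such that
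\[X_e=\big\{x:\{h\in[0,M):T^hx\in D\}=u_e\big\}\]
satisfies $\mu(X_e\mid\cK)>0$ on $C$, for every $e\in E$.

By (a), some non-atomic ergodic measure on binary sequences charges only words of $\mathcal W$. Let $w\in\{0,1\}^\NN$ be a typical sequence for it. The tails of $w$ are distinct. Moreover, for all $n$, $\ell$, $\eta>0$ and all eigenvalues $\lambda_1,\ldots,\lambda_s$ of $T$, the numbers $n'$ with
\begin{equation}\label{eq-return}
w[n',n'+\ell)=w[n,n+\ell),\qquad|\lambda_j^{n'-n}-1|<\eta\quad(j\le s)
\end{equation}
have positive lower density. Indeed, in the product of the shift with the rotation by $(\lambda_1,\ldots,\lambda_s)$, almost every point returns with positive lower density to each of its neighbourhoods. This property does not depend on the torus coordinate, and there are only countably many eigenvalues.

For a factor $v$ of $w$, let $\Lambda(v)$ be the set of $\ell$ such that $v(\ell)=1$ and $v[0,\ell)0$ is also a factor. Every factor occurs in two distinct tails, so it has an extension which can be continued in both ways. Extend $v$ by choosing $0$ whenever possible, and then choose $1$ at a late branching point. This adds exactly one element to $\Lambda(v)$, and that element can be arbitrarily large.

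Let $e_1,\ldots,e_m$ be distinct elements of $E$. We construct $n_1<\cdots<n_m$ and $\ell_1<\cdots<\ell_m$ such that, for each $i$,
\begin{itemize}
\item $\{\ell_1,\ldots,\ell_i\}=\Lambda(v_i)$ for some factor $v_i$;
\item $w[n_i,n_i+\ell_i)$ first occurs at $n_i$, and occurs again at $n_{i+1}$ if $i<m$;
\item $A_i=\bigcap_{j\le i}T^{-n_j}(C\cap X_{e_j})$ has positive measure.
\end{itemize}
Put $n_1=0$. Given $n_i$, we can choose $\ell_i$ by the previous paragraph, since the tails of $w$ are distinct. To choose $n_{i+1}$, write the indicator of $C\cap X_{e_{i+1}}$ as $\phi+\psi$, with $\phi$ its conditional expectation on $\cK$. Since $\phi>0$ on $C$, we have $\int_{A_i}\phi\circ T^{n_i}>0$. Approximating $\phi$ by a finite sum of eigenfunctions, we see that $\int_{A_i}\phi\circ T^{n'}$ is bounded below by a positive constant on a set of the form \eqref{eq-return} with $n=n_i$ and $\ell=\ell_i$. On the other hand, $\int_{A_i}\psi\circ T^{n'}\to0$ outside a set of density zero. So a suitable $n_{i+1}$ exists.

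The $n_i$ are exactly the first occurrences of those prefixes of $w[n_m,n_m+\ell_m)$ whose length lies in $\Lambda(v_m)$. This description is first-order in a sufficiently long prefix of $w$, so the sets $\{n_1,\ldots,n_m\}$ are coded. Reading the word of a typical $x\in A_m$ at these positions, we code the relation
\[\{(n_i,h):i\le m,\ h\in u_{e_i}\}.\]
The formula does not depend on $m$, $M$ or the system.

Let $e^*$ be the least element of $u_e$ which lies in no other $u_{e'}$. It exists because $e$ is such an element. The relation obtained from an enumeration of $E$ defines $E^*=\{e^*:e\in E\}$, which has $|E|$ elements. Intersecting $E^*$ with the range of the relation obtained from $F\subseteq E$ gives $\{e^*:e\in F\}$. Now apply Lemma \ref{lma-codes}(2).
\end{proof}

\subsection{Joinings close to the diagonal}
Let $\Zh$ be the profinite completion of $\ZZ$, with Haar measure and the map $g\mapsto g+1$. An \emph{infinite-step nilsystem} is an ergodic inverse limit of nilsystems.

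\begin{fact}[{\cite[Sections 9 and 10]{HK}}]\label{fact-HK}
An infinite-step nilsystem is the inverse limit of its Host--Kra factors $Y_1,Y_2,\ldots$. Here $Y_1$ is the Kronecker factor, and for $k\ge2$ the system $Y_k$ is an extension of $Y_{k-1}$ by a connected compact abelian group $U_k$.
\end{fact}

\begin{lem}\label{lma-join}
Let $Y$ be the product of an infinite-step nilsystem and a Bernoulli system. Let $g:Y\to\Zh$ be a factor map, and suppose that $f:Y\to\{0,1\}$ is measurable and is not a function of $g$. Then there is $\delta>0$ such that, for every $\varepsilon>0$, some ergodic self-joining $J$ of $Y$ with $g(y)=g(y')$ satisfies
\[0<J\big(f(y)\ne f(y')\mid g\big)<\varepsilon\]
on a subset of $\Zh$ of measure greater than $\delta$.
\end{lem}
\begin{proof}
All joinings below satisfy $g(y)=g(y')$. For any of them, the limit
\[\rho(y,y')=\lim_{q\to\infty}\lim_{S\to\infty}\frac1S\sum_{s<S}\big|f(T^{sq!}y)-f(T^{sq!}y')\big|\]
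exists almost surely. It is the conditional probability of $f(y)\ne f(y')$ given $g$ and the invariant sets, and it satisfies the triangle inequality. We shall find $G\subseteq\Zh$ of positive measure, and joinings $J$ such that $\rho>0$ almost surely on $\{g\in G\}$ while $J(f(y)\ne f(y'),\,g\in G)$ is arbitrarily small. The lemma then follows, with $\delta$ half the measure of $G$, by Markov's inequality and passage to an ergodic component.

Suppose first that $f$ depends on the Bernoulli coordinate. Let $G$ be the set of $g$ over which it does so with positive conditional probability. Let $y'$ have the same nilsystem coordinate as $y$, and resample each Bernoulli letter independently with probability $\eta>0$. This joining is ergodic. Resampling contracts functions of mean zero by a factor $1-\eta$ in $L^2$, so $\rho>0$ over $G$. Approximation by functions of finitely many letters shows that $J(f(y)\ne f(y'))\to0$ as $\eta\to0$.

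Otherwise we may assume that $Y$ is an infinite-step nilsystem, since $g$ does not depend on the weakly mixing Bernoulli coordinate. Put $Y_0=\Zh$. All roots of unity are eigenvalues of $Y_0$, so $Y_1$ is an extension of $Y_0$ by its identity component $U_1$. Let $\pi_k:Y\to Y_k$ be the factor maps, and $f_k=\EE(f\mid Y_k)$. For $k\ge1$, let $G_k$ be the set of $g$ over which $f_k\ne f_{k-1}$ with positive conditional probability. Since $f\ne f_0$, the union of the $G_k$ has positive measure.

For $g\in G_k$, the stabilizer in $U_k$ of $f_k$, as an $L^2$ function on the fibre over $g$, is a proper closed subgroup. It is Haar null because $U_k$ is connected. By Fubini's theorem, almost every $u\in U_k$ lies outside this stabilizer for almost every $g\in G_k$. Call such $u$ \emph{generic}. Let $J_{k,u}$ be the joining in which $\pi_k(y')=u\pi_k(y)$, and $y,y'$ are conditionally independent given $\pi_k(y)$. Almost every ergodic component of $J_{k,u}$ is a self-joining with $\pi_k(y')=u\pi_k(y)$, and hence satisfies
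\[\EE\big(f(y)-f(y')\mid\pi_k(y)\big)=f_k-f_k\circ u.\]
So for generic $u$ we have $\rho>0$ almost surely over $G_k$.

If $G=G_k\setminus\bigcup_{l>k}G_l$ has positive measure for some $k$, then $f=f_k$ over $G$. In this case use $J_{k,u}$, with $u$ generic and close to the identity.

In the remaining case, almost every point of $G=\bigcup G_l$ lies in infinitely many $G_l$. Use $J=J_{k,1}$ with $k$ large, so that $J(f(y)\ne f(y'))\le2\|f-f_k\|_1$ is small. It suffices to show that $\rho>0$ almost surely over $G_l$, for each $l>k$. Choose $u_1,\ldots,u_s\in U_l$ whose pairwise quotients are generic. Let $y\in Y$ and $z\in Y_l$ be conditionally independent over $Y_k$, and let $y_1,\ldots,y_s$ be independent lifts of $u_1z,\ldots,u_sz$ to $Y$. Each $(y,y_i)$ has law $J$, while $\rho(y_i,y_j)>0$ almost surely over $G_l$ for $i\ne j$. By the triangle inequality, the $s$ events $\{\rho(y,y_i)=0,\ g\in G_l\}$ are disjoint up to null sets. Their common probability is at most $1/s$, and $s$ is arbitrary.
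\end{proof}

\subsection{The system of an oscillating set}
Write $\EE_p$ for the limit of averages over the primes $p\le P$. Write $\EE^{\log}_n$ for the limit of logarithmic averages over $n\le N_k$, for a fixed sequence $N_k\to\infty$. Part (3) below is Tao's identity \cite{Tao}, in the form given by Frantzikinakis and Host.

\begin{fact}[{\cite[Section 3]{FH}}]\label{fact-FH}
Let $\Al$ be a compact metric space, and $\mu$ a shift-invariant probability measure on $\Al^\ZZ$.
\begin{itemize}
\item[(1)] There is a shift-invariant measure $\widetilde\mu$ on $\Al^\ZZ$ such that, for all bounded Borel functions $F_h$,
\[\int\prod_{|h|\le m}F_h(x_h)\,d\widetilde\mu=\EE_p\int\prod_{|h|\le m}F_h(x_{ph})\,d\mu.\]
\item[(2)] Almost every ergodic component of $\widetilde\mu$ is a factor of the product of an infinite-step nilsystem and a Bernoulli system.
\item[(3)] For bounded sequences $a_h$, provided all the limits exist,
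\[\EE_p\,\EE^{\log}_n\prod_{|h|\le m}a_h(pn+ph)=\EE_p\,\EE^{\log}_n\prod_{|h|\le m}a_h(n+ph).\]
\end{itemize}
\end{fact}

We also need the non-pretentious case of \cite[Theorem 3.1]{TT}, which we state after averaging over the scales.

\begin{fact}\label{fact-TT}
There is $c>0$ with the following property. Let $g_1,g_2$ be multiplicative functions bounded by $1$, and let $1\le\mathcal L\le\log X$. Suppose that
\[\sum_{p\le X^2}\frac{1-\operatorname{Re}\big(g_1(p)\chi(p)p^{it}\big)}p\ge\log\mathcal L\]
for all $|t|\le X^2$ and all Dirichlet characters $\chi$ of modulus at most $\log X$. Then, for each $h\ge1$,
\[\sum_{\sqrt X<n\le X}\frac{g_1(n)g_2(n+h)}n\ll_h\mathcal L^{-c}\log X.\]
\end{fact}

\begin{lem}\label{lma-Omega}
Let $b=\kappa*\tau$, where $\tau:\ZZ\to\RR$ is bounded and $\kappa:\ZZ\to\RR$ is finitely supported with sum zero. Then $\EE^{\log}_n\,b(\Omega(n))\,b(\Omega(n+h))=0$ for every $h\ge1$.
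\end{lem}
\begin{proof}
It suffices to show that the logarithmic sum over $\sqrt X<n\le X$ is $o(\log X)$. Since $\widehat\kappa(0)=0$, we can approximate $\kappa$ in $\ell^1(\ZZ)$ by sequences whose Fourier transforms vanish near $0$. So in the first factor we may replace $\kappa$ by a summable sequence whose transform vanishes within some distance $\eta>0$ of the integers. By the Hardy--Ramanujan theorem, we may then truncate $\tau$, and the second factor $b$, to $|j|\le3\log\log X$. By Fourier inversion, the resulting sum is at most $O((\log\log X)^2)$ times the supremum of the sums in Fact \ref{fact-TT}, taken over
\[g_1=e^{2\pi i\alpha\Omega},\qquad g_2=e^{2\pi i\alpha'\Omega},\qquad\operatorname{dist}(\alpha,\ZZ)\ge\eta,\quad\alpha'\in\RR.\]

It remains to check that $\mathcal L$ can be taken to be a fixed positive power of $\log X$. Put $X_0=\exp((\log X)^{3/4})$. By the Vinogradov--Korobov zero-free region and Siegel's theorem,
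\[\sum_{X_0<p\le X}\frac{\chi(p)p^{it}}p=1_{\chi\text{ principal}}\int_{\log X_0}^{\log X}e^{itv}\,\frac{dv}v+O(1)=r+O(1),\]
where $r$ is real and $0\le r\le\frac14\log\log X$. These primes therefore contribute $\frac14\log\log X-r\cos2\pi\alpha+O(1)\gg_\eta\log\log X$ to the sum in the hypothesis of Fact \ref{fact-TT}.
\end{proof}

\begin{prop}\label{prop-osc}
If an oscillating set $B\subseteq\NN_W$ is definable, then so is multiplication.
\end{prop}
\begin{proof}
Let $\mathcal W$ consist of the factors of $1_B$, and the sums modulo $2$ of two factors of equal length. We verify the hypotheses of Lemma \ref{lma-rec}.

\emph{The systems.} Let $\mathcal C$ be the set of powerful numbers in $\NN_W$, including $1$. Extend each $\tau_c$ by zero to the negative integers. For $j\in\ZZ$, define $\theta^j\in\{0,1\}^{\mathcal C\times\NN}$ by $\theta^j(c,s)=\tau_c(j+s-\Omega(c))$. Put
\[\Al=\{0,1\}^{\mathcal C\times\NN}\times\Zh,\qquad\xi_i(n)=(\theta^{\Omega(n)-i},n)\quad(i=0,1,2).\]
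Choose $(N_k)$ so that the logarithmic distribution of $(\xi_i(n+h))_{h\in\ZZ}$ converges, for each $i$, to a shift-invariant measure $\mu_i$ on $\Al^\ZZ$.

The first coordinate of $\xi_{i+1}(pn)$ is that of $\xi_i(n)$, and the primes equidistribute in $\Zh^\times$. So Fact \ref{fact-FH}(3) gives the following description, for $i=0,1$. If $(\theta_h,g+h)_h$ has law $\mu_i$, and $u$ is an independent Haar-random element of $\Zh^\times$, then
\begin{equation}\label{eq-Tao}
\big(\theta_h,u(g+h)\big)_h\quad\text{has law}\quad\widetilde\mu_{i+1}.
\end{equation}
We can recover $u$ from this sequence, so $\mu_1$ is a factor of $\widetilde\mu_2$. Hence almost every ergodic component $\nu$ of $\mu_1$ is a factor of a product $Y$ as in Fact \ref{fact-FH}(2).

Almost every $g\in\Zh$ has a finite powerful part $c(g)$. Define $f:\Al\to\{0,1\}$ by $f(\theta,g)=\theta(c(g),0)$ if $c(g)$ is finite and $g$ is coprime to $W$, and by $f(\theta,g)=0$ otherwise. Then $f(\xi_0(n))=1_B(n)$. Replacing $c(g)$ by the powerful part of $\gcd(g,P!)$ gives a continuous function. This changes $f$ only for a set of $g$ whose Haar measure, and whose upper density in $\NN$, tend to $0$ as $P\to\infty$. Therefore the $\mu_0$-probability of any word in the $f(x_h)$ is its logarithmic frequency in $1_B$. In particular, almost surely all factors of $(f(x_h))_h$ occur in $1_B$. Since $f(\theta,ug)=f(\theta,g)$, the same holds under $\widetilde\mu_1$ by \eqref{eq-Tao}. As $\widetilde\mu_1$ is the average of the measures $\widetilde\nu$, it holds under $\widetilde\nu$ for almost every $\nu$.

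\emph{The function $f$ is not determined by $g$.} With $K$ as in Definition \ref{dfn-kinds}(3), put
\[\beta(\theta,g)=\theta(1,0)-\frac1{K+1}\sum_{s=0}^K\theta(1,s).\]
Under $\mu_1$ we have $\beta(x_0)\ne0$ almost surely, and the functions $\beta(x_h)$ are pairwise orthogonal by Lemma \ref{lma-Omega}. So the ergodic averages of $\beta(x_0)$ under every power of the shift tend to zero. It follows that $\EE_\nu(\beta\mid g)=0$ for almost every $\nu$. The $g$ which are squarefree and coprime to $W$ form a set of positive measure, and over this set $f=1_{\beta>0}$. Hence $f$ is not a function of $g$ under $\nu$. Fix a component $\nu$ with all the properties obtained so far.

\emph{Prime steps remove pair correlations.} Let $J$ be an ergodic self-joining of $\nu$ over $\Zh$, viewed as a measure on $(\Al^2)^\ZZ$. Let $\psi$ and $F$ be bounded Borel functions of one letter, with $\EE_J(\psi\mid g)=0$. By ergodicity, all eigenfunctions with rational frequency are functions of $g$, so the spectral measure of $\psi(x_0)$ has no rational atom. By Vinogradov's theorem, $\EE_p\,e^{2\pi iph\alpha}=0$ for irrational $\alpha$ and $h\ne0$. The spectral theorem then gives
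\begin{equation}\label{eq-orth}
\int F(x_0)\psi(x_h)\,d\widetilde J=0\qquad(h\ne0).
\end{equation}
Let $\cK$ be the Kronecker $\sigma$-algebra of $\widetilde J$. Taking $F=\psi$ shows that $\psi(x_0)\perp L^2(\cK)$. On the other hand $g(x_0)$ is $\cK$-measurable, because its residue modulo $q$ is $T^q$-invariant. Both marginals of $\widetilde J$ equal $\widetilde\nu$.

Apply this to the diagonal joining and $\psi=f-\EE_\nu(f\mid g)\neq0$. We find that $f(x_0)$ is not $\cK$-measurable, so $(f(x_h))_h$ is not almost surely periodic under $\widetilde\nu$. This is condition (a).

\emph{Condition (b).} Take $\delta$ from Lemma \ref{lma-join}, applied to $Y$. Given $M$, let $J$ be the image in $(\Al^2)^\ZZ$ of the joining provided for $\varepsilon=\delta/(4M)$. Let $D\subseteq\Al^2$ be the set of letters on whose two halves $f$ differs. The set $\{x_0\in D\}$ is readable for $\widetilde J$. Put $\rho(g)=J(x_0\in D\mid g)$. Choose $G\subseteq\Zh$ of measure at least $\delta$ on which $\rho$ is less than $\varepsilon$ and bounded away from zero, and put $D'=D\cap\{g\in G\}$.

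Apply the preceding discussion with $\psi=1_{D'}-\rho1_G$ and $F=1_{D'}/\rho$. It gives
\[\widetilde J(x_0\in D'\mid\cK)=(\rho1_G)(g(x_0)),\qquad\int F(x_0)1_{D'}(x_h)\,d\widetilde J\le\varepsilon\quad(h\ne0).\]
Consequently the $\cK$-measurable function
\[\frac1{\rho(g(x_0))}\sum_{0<|h|<M}\widetilde J(x_0\in D',\ x_h\in D'\mid\cK)\]
has integral at most $2M\varepsilon=\delta/2$ over $\{g(x_0)\in G\}$. It is therefore less than $1$ on a subset $C_0\in\cK$ of that event, of measure at least $\delta/2$. On $C_0$ there is positive conditional probability that $x_0\in D'$ and $x_h\notin D'$ for all $0<|h|<M$.

The set $\{e\in[0,M):T^ex\in C_0\}$ has expected size at least $\delta M/2$. So it takes some value $E$ of at least this size on a set $C\in\cK$ of positive measure. For $x\in C$ and $e\in E$ we have $g(x_e)\in G$, so $x_e\in D$ if and only if $x_e\in D'$. Thus (b) holds with $\delta/2$.
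\end{proof}

\section{Adding more variables}\label{secRel}

Until the Main Theorem, \emph{assume that multiplication is not definable in $\cN$}. We first combine the three preceding sections.

\begin{thm}\label{thm-unary}
A definable symmetric set $A\subseteq\NN_W$ contains either all or none of $\NN_W\setminus\{1\}$.
\end{thm}
\begin{proof}
Suppose that neither $A$ nor its complement is avoidable, as witnessed by $(c_0,K_0)$ and $(c_1,K_1)$. By symmetry we may take $c_0$ and $c_1$ coprime. Then $\tau_{c_0c_1}$ takes both values on any $\max(K_0,K_1)+1$ consecutive arguments. So $A_{c_0c_1}$ is oscillating, contrary to Proposition \ref{prop-osc}.

We may thus assume that $A$ is avoidable. Suppose it has an element greater than $1$. Let $d$ be the least positive exponent occurring in an element of $A$, say in $cp^d$ with $p\nmid c$. If $d\ge2$ then $A_c$ is sparse, contrary to Corollary \ref{crl-sparse}. If $d=1$ then $A_c$ is avoidable and contains all primes not dividing $Wc$, contrary to Proposition \ref{prop-avoid}.
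\end{proof}

The passage to relations takes two lemmas. The first deals with arguments which have the same prime factors. The second allows us to remove one prime at a time in all other cases.

\begin{lem}\label{lma-rad}
Let $S\subseteq\NN_W^2$ be definable and symmetric. If $S(x,y)$ implies $x\ne y$ and $\rad(x)=\rad(y)$, then $S$ is empty.
\end{lem}
\begin{proof}
Suppose not. We may assume that $S$ is closed under exchanging its arguments.

Suppose first that in some pair of $S$ a prime $q$ has the same positive exponent in both entries. Then $S$ contains a pair $(cp^aq^e,c'p^bq^e)$ with $1\le a<b$, where $p\ne q$ and neither prime divides $cc'$. Put $S'=S_{c,c'}$ and $W'=Wcc'$. By Theorem \ref{thm-unary} and symmetry, the truth value of
\[S'(p^iz,p^{i+b-a}z)\qquad(p\nmid W',\ z\in\NN_{W'p}\setminus\{1\})\]
is a function $\sigma(i)$ of $i$ alone. We have $\sigma(0)=0$ and $\sigma(a)=1$.

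Given $p\nmid W'$ and $H$, choose a large $N$ such that every integer in $I=[N,N+H]$ has powerful part at most $\sqrt N$. Then $I$ contains no power of $p$. Suppose that $S'(x,y)$ holds, with $x$ and $y/p^{b-a}$ in the real interval $I$. Since $\rad(x)\mid y$, the fraction $y/x$ has denominator at most $\sqrt N$. It is within $p^{b-a}H/N$ of $p^{b-a}$, so it equals $p^{b-a}$. The set of such $x$ is therefore $\{x\in I\cap\NN_{W'}:\sigma(v_p(x))=1\}$, contrary to Lemma \ref{lma-val}.

Suppose now that there is no such prime $q$. By Theorem \ref{thm-unary}, the projection of $S$ contains the primes not dividing $W$. So there is a least $d$ such that a prime has exponents $(1,d)$ in some pair of $S$, and $d\ge2$. Write this pair as $(cp,c'p^d)$, and put $S'=S_{c,c'}$. Then $S'(p,p^d)$ holds for all large $p$. Moreover, if $S'(x,y)$ and $x=mz$ with $m$ the powerful part of $x$, then $z^d\mid y$.

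For each $x\in[N,3N]$ take the least $y\le(3N)^d$ with $S'(x,y)$, if there is one. Let $B_N$ be the set of these $y$. The sets $B_N$ are coded and contain $p^d$ for all $p\in[N,3N]$, when $N$ is large. If $m\le Q^{1/d}/3$, then $y/z^d\le(3m)^d\le Q$, so $y\in\cS_Q$. Only $O(NQ^{-1/(2d)})$ values of $x$ have larger $m$. This contradicts Proposition \ref{prop-sparse}.
\end{proof}

\begin{lem}\label{lma-local}
Let the relations $R^p\subseteq\NN_W^s$, for $p\nmid W$, be defined by instances of one formula. Suppose that, for $z_1,\ldots,z_s\in\NN_{Wp}\setminus\{1\}$, the truth value of
\[R^p(p^{a_1}z_1,\ldots,p^{a_s}z_s)\]
is a function $\Phi(\bar a,\pi)$, independent of $p$, of $\bar a$ and the partition $\pi$ of $\{1,\ldots,s\}$ given by equality of the $z_i$. Then it depends only on which of the arguments $p^{a_i}z_i$ are equal.
\end{lem}
\begin{proof}
Call $(\bar a,\pi)$ \emph{proper} if the arguments are distinct. By identifying variables, it suffices to show that $\Phi$ is constant on proper pairs.

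First let $\pi$ be the partition into singletons. Fix all arguments but the $i$-th. Let that one range over a long interval containing no number of the form $p^a$ or $p^az_j$ with $j\ne i$. Lemma \ref{lma-val} shows that $\Phi(\bar a,\pi)$ does not depend on $a_i$. So it is constant, and after taking complements we may assume that it is false.

Suppose that $\Phi(\bar a,\pi)$ is true for a proper pair, and choose one with as many classes as possible. Let $J$ be a class with at least two elements. The exponents $a_i$ for $i\in J$ are distinct; let $a_k$ be the largest. Fix the arguments outside $J$ in accordance with $(\bar a,\pi)$. Given $H$, choose $N>H$ such that the disjoint intervals
\[I_i=[p^{a_i}N,\,p^{a_i}(N+H)]\qquad(i\in J)\]
contain no number of the form $p^a$ or $p^az_j$ with $j\notin J$.

Suppose that $R^p$ holds with arguments $x_i\in I_i$ for $i\in J$. The corresponding pair is proper and its partition refines $\pi$, so its partition equals $\pi$. Thus $x_i/x_k$ is a power of $p$, which must be $p^{a_i-a_k}$ because $H<N$. The set of possible $x_k$ is therefore $\{y\in I_k\cap\NN_W:\sigma(v_p(y))=1\}$. Here $\sigma(b)=1$ means that the exponents $a_i-a_k+b$, for $i\in J$, are non-negative and make $\Phi$ true. Since $\sigma(0)=0$ and $\sigma(a_k)=1$, this contradicts Lemma \ref{lma-val}.
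\end{proof}

\begin{thm}\label{thm-rel}
Every definable symmetric relation $R\subseteq\NN_W^r$ is the restriction of a trivial relation.
\end{thm}
\begin{proof}
We use induction on $r$, for all $W$ at once. The case $r=1$ is Theorem \ref{thm-unary}. Let $r\ge2$, and call a tuple \emph{non-degenerate} if its entries are distinct and greater than $1$. The induction hypothesis covers the other tuples, so we must show that $R$ is constant on the non-degenerate ones.

Let $\bar x$ be non-degenerate, and suppose that a prime $q$ divides exactly the $x_i$ with $i\in I$, where $0<|I|<r$. We claim that these entries can be replaced by distinct new primes without changing the truth value of $R$. We remove the other prime factors $p$ of $x_1\cdots x_r$ from these entries one at a time; there is at least one such $p$. At each stage, write the current tuple as
\[c_ip^{a_i}z_i\quad(i\in I),\qquad c_ip^{a_i}\quad(i\notin I).\]
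Here the $c_i$ are composed of original primes other than $p$ and $q$. Each $z_i>1$ is a power of $q$ at the first stage, and a new prime at later stages. Put $W'=Wc_1\cdots c_r$. For each prime $\ell\nmid W'$, let $R^\ell\subseteq\NN_{W'}^I$ be obtained from $R_{\bar c}$ by substituting $\ell^{a_i}$ for the arguments with $i\notin I$. For fixed exponents $b_i$, the relation $R^\ell((\ell^{b_i}y_i)_{i\in I})$ on $\NN_{W'\ell}$ is definable and symmetric. It is trivial by induction, and by symmetry it is given by the same equations for all $\ell$. So Lemma \ref{lma-local} applies, and we may replace the $p^{a_i}z_i$ by new primes satisfying the same equalities. The entries remain distinct, and the claim follows.

If some entries have not been replaced, apply the claim to a prime dividing one of them, and repeat. Thus every non-degenerate tuple whose entries do not all have the same radical has the truth value of a tuple of distinct primes. After taking complements, assume that this value is false. The projection of the non-degenerate part of $R$ to its first two coordinates then satisfies the hypothesis of Lemma \ref{lma-rad}, so it is empty.
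\end{proof}

\begin{mthm}
Let $R$ be an $r$-ary relation on the positive integers.
\begin{itemize}
\item[(1)] If $R$ is purely multiplicative, then either $R$ is trivial or multiplication is definable in $\langle\NN,+,R\rangle$. In particular, the theory of $\langle\NN,+,R\rangle$ is decidable if and only if $R$ is trivial.
\item[(2)] More generally, let $R$ be invariant under the permutations of the primes outside a finite set $S$, and suppose that multiplication is not definable in $\langle\NN,+,R\rangle$. Let $x'$ denote the largest divisor of $x$ with no prime factor in $S$. Then the truth of $R(\bar x)$ depends only on the valuations $v_p(x_i)$ for $p\in S$, and on the equalities among $1,x'_1,\ldots,x'_r$.
\end{itemize}
\end{mthm}
\begin{proof}
For (2), let $\cN=\langle\NN,+,R\rangle$ and $W=\prod_{p\in S}p$. For numbers $s_1,\ldots,s_r$ composed of primes in $S$, the relation $R(s_1y_1,\ldots,s_ry_r)$ on $\NN_W$ is definable and symmetric. Apply Theorem \ref{thm-rel}. The case $S=\emptyset$ gives the dichotomy in (1). Finally, trivial relations are definable in Presburger arithmetic, which is decidable, while the theory of $\langle\NN,+,\times\rangle$ is not.
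\end{proof}

\begin{cor}
Let $A$ be a set of positive integers in which membership depends only on the multiset of exponents in the prime factorization. If $A$ contains some but not all integers greater than $1$, then $\langle\NN,+,A\rangle$ defines multiplication. For each $k\ge1$, this applies to
\begin{itemize}
\item[(1)] the $k$-th powers of primes, and in particular the primes;
\item[(2)] the numbers with exactly $k$ prime factors, or with exactly $k+1$ divisors;
\item[(3)] the $(k+1)$-full numbers, the prime powers, and the perfect powers;
\item[(4)] each level set of the Liouville function and of the M\"obius function.
\end{itemize}
\end{cor}

\section{Concluding remarks}

\subsection{The case of finitely many named primes}
In part (2) of the Main Theorem one cannot conclude that $R$ is definable in Presburger arithmetic. The decidable traces of B\"uchi and Semenov mentioned in the introduction are counterexamples. A third behaviour also appears there: with predicates for the powers of $2$ and the powers of $3$, Presburger arithmetic is undecidable \cite{HS} but does not define multiplication \cite{Schulz}. Part (1) shows that no purely multiplicative relation behaves in this way.

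\subsection{On the role of the order}
Each of our codes cuts intervals out of a definable set, and the theorem fails without the order. For example, $\langle\ZZ,+\rangle$ with the squarefree integers of both signs is decidable \cite{BT}. Under Dickson's conjecture, the same is true with the primes and their negatives \cite{KS}.

\subsection{A connection to Skolem arithmetic}
Theorem \ref{thm-rel} applies to every decidable expansion of Presburger arithmetic, including the expansion by $\lfloor\alpha x\rfloor$ for a positive quadratic $\alpha$. The only relations definable both in such a structure and, without parameters, in Skolem arithmetic are the trivial ones.

\medskip
The Main Theorem reduces the classification of decidable traces with parameters to the following problem about valuations.

\medskip
\textbf{Question.} Let $R$ be definable with parameters in Skolem arithmetic, and suppose that $\langle\NN,+,R\rangle$ is decidable. Is there $k\geq2$ such that $R$ is definable either in B\"uchi arithmetic of base $k$, or from addition and multiplication restricted to the powers of $k$?

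\begin{thebibliography}{99}

\bibitem{BJW} P.~T. Bateman, C.~G. Jockusch and A.~R. Woods, \emph{Decidability and undecidability of theories with a predicate for the primes}, J. Symb. Log. 58 (1993), 672--687.

\bibitem{Bes} A. B\`es, \emph{A survey of arithmetical definability}, Bull. Belg. Math. Soc. Simon Stevin (2001), suppl., 1--54.

\bibitem{Besi} A.~S. Besicovitch, \emph{On the linear independence of fractional powers of integers}, J. London Math. Soc. 15 (1940), 3--6.

\bibitem{BT} N. Bhardwaj and C.-M. Tran, \emph{The additive groups of $\ZZ$ and $\QQ$ with predicates for being square-free}, J. Symb. Log. 86 (2021), 1324--1349.

\bibitem{Buchi} J.~R. B\"uchi, \emph{Weak second-order arithmetic and finite automata}, Z. Math. Logik Grundlagen Math. 6 (1960), 66--92.

\bibitem{CR} D. Charamaras and F.~K. Richter, \emph{Asymptotic independence of $\Omega(n)$ and $\Omega(n+1)$ along logarithmic averages}, preprint, 2024.

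\bibitem{FH} N. Frantzikinakis and B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018), 869--931.

\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.

\bibitem{Hier} P. Hieronymi, \emph{Expansions of the ordered additive group of real numbers by two discrete subgroups}, J. Symb. Log. 81 (2016), 1007--1027.

\bibitem{HS} P. Hieronymi and C. Schulz, \emph{A strong version of Cobham's theorem}, Proc. 54th ACM Symposium on Theory of Computing, 2022.

\bibitem{HT} P. Hieronymi and M. Tychonievich, \emph{Interpreting the projective hierarchy in expansions of the real line}, Proc. Amer. Math. Soc. 142 (2014), 3259--3267.

\bibitem{HW} P. Hieronymi and E. Walsberg, \emph{Interpreting the monadic second order theory of one successor in expansions of the real line}, Israel J. Math. 224 (2018), 39--55.

\bibitem{HK} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.

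\bibitem{KS} I. Kaplan and S. Shelah, \emph{Decidability and classification of the theory of integers with primes}, J. Symb. Log. 82 (2017), 1041--1050.

\bibitem{KNO} T. Karimov, J. Nieuwveld and J. Ouaknine, \emph{Rich sequences and decidability of arithmetic theories}, arXiv:2609.20415.

\bibitem{KVZ} M. Khani, A.~N. Valizadeh and A. Zarei, \emph{Model-completeness and decidability of the additive structure of integers expanded with a function for a Beatty sequence}, Ann. Pure Appl. Logic 175 (2024).

\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi 11 (2023), e29.

\bibitem{May} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. 181 (2015), 383--413.

\bibitem{Nie} J. Nieuwveld, \emph{On Presburger arithmetic expanded with prime numbers}, arXiv:2611.32977.

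\bibitem{Pintz} J. Pintz, \emph{Polignac numbers, conjectures of Erd\H{o}s on gaps between primes, arithmetic progressions in primes, and the bounded gap conjecture}, in: From Arithmetic to Zeta-Functions, Springer, 2016.

\bibitem{Poly} D.~H.~J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. 1 (2014), Art. 12. Numbering as in arXiv:1407.4897.

\bibitem{Put} H. Putnam, \emph{Decidability and essential undecidability}, J. Symb. Log. 22 (1957), 39--54.

\bibitem{Rob} J. Robinson, \emph{Definability and decision problems in arithmetic}, J. Symb. Log. 14 (1949), 98--114.

\bibitem{Schulz} C. Schulz, \emph{Undefinability of multiplication in Presburger arithmetic with sets of powers}, arXiv:2209.11858.

\bibitem{Sem} A.~L. Semenov, \emph{Logical theories of one-place functions on the set of natural numbers}, Math. USSR Izv. 22 (1984), 587--618.

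\bibitem{Sze} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative correlations and some problems on prime factors of consecutive integers}, arXiv:2512.01739.

\bibitem{Woods} A.~R. Woods, \emph{Some problems in logic and number theory, and their connections}, Ph.D. thesis, University of Manchester, 1981.

\end{thebibliography}

\end{document}
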